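\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\iDes}{iDes}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\arm}{arm}
\DeclareMathOperator{\leg}{leg}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hilb}{Hilb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cla}[thm]{Claim}
\newtheorem*{haiman}{Haiman's Theorem}
\newtheorem*{hhl}{Haglund--Haiman--Loehr Formula}
\numberwithin{equation}{section}

\begin{document}

\title{Descent Representations of Garsia--Haiman Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
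\maketitle

\begin{abstract}
The Garsia--Stanton basis filters the coinvariant algebra of the symmetric
group by descent representations. We extend this filtration to the
Garsia--Haiman module of every partition. The factors are indexed by descent
sets of fillings, and their characters are the LLT polynomials in the
Haglund--Haiman--Loehr formula. That formula is thus realized, term by term,
by a chain of invariant ideals. The proof constructs a flat deformation of the
module by explicit seminormal matrices, in which Haglund's inversion number is
the degree of a leading coefficient. We also obtain a refinement of the
Lascoux--Sch\"utzenberger rule for Garsia--Procesi rings.
\end{abstract}

\section{Introduction}

\subsection{Outline}

This paper gives a module-theoretic meaning to the expansion of Macdonald
polynomials by descent sets.

Adin, Brenti and Roichman \cite{ABR} used the descent monomials of Garsia and
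Stanton \cite{GS} to filter the coinvariant algebra of $S_n$. The factors are
Solomon's descent representations, whose characters are ribbon Schur functions.
The coinvariant algebra is the one-column case of the bigraded modules $R_\mu$
of Garsia and Haiman \cite{GH93}. By Haiman's theorem \cite{Hai}, the character
of $R_\mu$ is the modified Macdonald polynomial $\widetilde H_\mu$.

At the level of characters, the decomposition by descent sets extends to all
shapes. The formula conjectured by Haglund \cite{Hag} and proved by Haglund,
Haiman and Loehr \cite{HHL} writes $\widetilde H_\mu$ as a sum over descent sets
of fillings of $\mu$. Up to a monomial factor, each term is the
Lascoux--Leclerc--Thibon (LLT) polynomial \cite{LLT} of a tuple of ribbons.
Grojnowski and Haiman \cite{GrH} proved that these terms are Schur positive,
using Kazhdan--Lusztig theory. Cho and Oh \cite{CO} recently derived the formula
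from the Carlsson--Mellit algebra. It is natural to ask where the individual
terms lie inside the ring $R_\mu$.

Earlier work on this kind of question treats special shapes or special degrees.
For hooks, Adin, Remmel and Roichman \cite{ARR} found bases of $R_\mu$ and a
decomposition into descent representations, by a construction different from
ours. Assaf and Garsia \cite{AG} found a basis for two columns. Carlsson and
Chou \cite{CC} found a descent basis for the Garsia--Procesi ring, which is the
part of $R_\mu$ of degree zero in one set of variables. Chou \cite{Ch} found
bases for the part of top degree in one set of variables.

Here we treat all shapes and all degrees. Using descent monomials in each column
we define a chain of $S_n$-stable ideals in $R_\mu$, and we prove that its
factors have the required LLT characters. The proof takes Haiman's theorem and
the Haglund--Haiman--Loehr formula as input, and does not use LLT positivity.
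Its main step is a divisibility lemma for a deformation of $R_\mu$.

Several ingredients come from earlier work. The parameters $\alpha_j,\beta_r$
below are those of the orbit harmonics of Garsia and Haiman \cite{GH96}. The map
to a sum of tensor products of coinvariant algebras was used in \cite{CC} for
Garsia--Procesi rings. Our operators $T_i$ are seminormal forms for the
degenerate affine Hecke algebra (cf.\ \cite{Lu,Ram}), and $\Pi$ is modelled on
the raising operator of Knop and Sahi \cite{KS}. For one column, the resulting
model is essentially Griffeth's description of coinvariant algebras by Jack
polynomials \cite{Gr}. The passage to an associated graded module in
Subsection~4.2 is reminiscent of the construction of Kumar and Thomsen \cite{KT}
for nearly rectangular shapes.

\subsection{Main Results}

Let $\mu$ be a partition of $n\ge2$, drawn with its longest row at the bottom,
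and let $h_1\ge\dots\ge h_\ell$ be the heights of its columns. The cell in row
$r$ and column $j$ is $(r,j)$. Put
\[
\Delta_\mu:=\det\bigl(x_i^{\,j-1}y_i^{\,r-1}\bigr)_{1\le i\le n,\ (r,j)\in\mu}.
\]
The \emph{Garsia--Haiman module} is
$R_\mu:=\Q[x_1,\dots,x_n,y_1,\dots,y_n]/I_\mu$, where $I_\mu$ is the ideal of
all $p$ with $p(\partial_x,\partial_y)\Delta_\mu=0$. The group $S_n$ permutes
the pairs $(x_i,y_i)$. The variables $q$ and $t$ record the degrees in $x$ and
in $y$, respectively.

\subsubsection{Statistics on Fillings}

A \emph{filling} is a bijection $\sigma:\mu\to[n]:=\{1,\dots,n\}$. The
\emph{reading order} runs through the rows from top to bottom, and through each
row from left to right. Let $c^-$ and $c^+$ be the cells directly below and above
a cell $c$. Let $\arm(c)$ and $\leg(c)$ be the numbers of cells of $\mu$ to the
right of $c$ in its row and above $c$ in its column.

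Let $\mu^\circ$ be the set of cells outside the bottom row. For
$D\subseteq\mu^\circ$ put
\[
\maj(D):=\sum_{c\in D}(\leg(c)+1),\qquad \arm(D):=\sum_{c\in D}\arm(c).
\]
Two cells \emph{attack} each other if they lie in the same row, or in consecutive
rows with the upper cell strictly to the right of the lower one. Let
$\Inv(\sigma)$ be the set of attacking pairs $(c,c')$ such that $c$ precedes $c'$
in reading order and $\sigma(c)>\sigma(c')$. Following \cite{HHL}, define
\begin{align*}
\Des(\sigma)&:=\{c\in\mu^\circ\mid\sigma(c)>\sigma(c^-)\},\\
\maj(\sigma)&:=\maj(\Des(\sigma)),\\
\inv(\sigma)&:=|\Inv(\sigma)|-\arm(\Des(\sigma)),\\
\iDes(\sigma)&:=\{i\in[n-1]\mid i+1\text{ is read before }i\}.
\end{align*}
Finally, let $d_\sigma(c)$ be the number of descents of $\sigma$ at or below $c$
in its column.

\subsubsection{Descent Representations}

Let $C=(C_1,\dots,C_\ell)$ be an ordered set partition of $[n]$ with $|C_j|=h_j$.
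Let $V_C$ be the tensor product, over $j$, of the coinvariant algebras in the
variables $\{y_i\mid i\in C_j\}$, and let $V:=\bigoplus_C V_C$. The columns of a
filling $\sigma$ form such a set partition $C(\sigma)$. The \emph{descent
monomials}
\[
a_\sigma:=\prod_{c\in\mu}y_{\sigma(c)}^{\,d_\sigma(c)}\in V_{C(\sigma)}
\]
form a basis of $V$. Introduce variables $\alpha=(\alpha_1,\dots,\alpha_\ell)$
of bidegree $(1,0)$, and let
\[
\psi:\Q[\alpha][x,y]\longrightarrow V[\alpha]
\]
be the map whose component in $V_C[\alpha]$ substitutes $x_i=\alpha_j$ for
$i\in C_j$.

Order the subsets of $\mu^\circ$ totally: $D<D'$ if the last cell, in reading
order, of their symmetric difference belongs to $D'$. Let $V_{\ge D}$ be the
span of all $a_\sigma$ with $\Des(\sigma)\ge D$, and put
\[
J_{\ge D}:=\bigl\{\,p|_{\alpha=0}+I_\mu\ \big|\ \psi(p)\in V_{\ge D}[\alpha]\,\bigr\}
\subseteq R_\mu .
\]
Define $J_{>D}$ in the same way. The \emph{descent representation} of $D$ is
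\[
R_{\mu,D}:=J_{\ge D}/J_{>D}.
\]
When $\mu$ is one column, these are the descent representations of \cite{ABR}.

\begin{thm}[See Subsection 5.2]\label{main}
For every partition $\mu$, the spaces $J_{\ge D}$ form a filtration of $R_\mu$ by
bihomogeneous $S_n$-stable ideals. For every $D\subseteq\mu^\circ$,
\[
\Frob(R_{\mu,D})
=\sum_{\Des(\sigma)=D}q^{\inv(\sigma)}t^{\maj(\sigma)}F_{\iDes(\sigma)}
=q^{-\arm(D)}\,t^{\maj(D)}\,G_{\mu,D}.
\]
\end{thm}

Here $\Frob$ is the bigraded Frobenius characteristic, $F_I$ is a fundamental
quasisymmetric function, and $G_{\mu,D}$ is the LLT polynomial of the tuple of
ribbons determined by $D$. See Subsection~2.3.

\medskip\noindent\textbf{Example.} For $\mu=(2,2)$ the four descent
representations, in increasing order of $D$, have the following characters.
\[
\begin{array}{c|l}
D&\Frob(R_{\mu,D})\\ \hline
\emptyset& s_4+q\,s_{31}+q^2s_{22}\\
\{(2,1)\}& t\,(s_{31}+q\,s_{211})\\
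\{(2,2)\}& t\,(q\,s_{31}+q^2s_{211})\\
\{(2,1),(2,2)\}& t^2(s_{22}+q\,s_{211}+q^2s_{1111})
\end{array}
\]

\subsubsection{A Seminormal Model}

Let $\hbar$ be one more variable of bidegree $(1,0)$. For $c=(r,j)$ put
$\xi_c:=\alpha_j+r\hbar$. Let $M$ be the space of all functions from the set of
fillings to $\Q(\alpha,\hbar)$. Let $X_i\in M$ be the function
$\sigma\mapsto\xi_{\sigma^{-1}(i)}$; it acts on $M$ by multiplication.

Let $s_i\sigma$ be obtained from $\sigma$ by exchanging the entries $i$ and $i+1$.
With $\delta:=X_i(\sigma)-X_{i+1}(\sigma)$, define
\begin{equation}\label{T}
(T_if)(\sigma):=
\begin{cases}
f(\sigma),&\text{if $i$ is directly above $i+1$,}\\
-f(\sigma),&\text{if $i+1$ is directly above $i$,}\\
\frac{\hbar}{\delta}f(\sigma)+\bigl(1-\frac{\hbar}{\delta}\bigr)f(s_i\sigma),
&\text{otherwise.}
\end{cases}
\end{equation}
Let $\sigma^\dagger$ be obtained from $\sigma$ by replacing the entry $1$ by $n$
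and decreasing every other entry by one. Define
\[
(\Pi f)(\sigma^\dagger):=
\begin{cases}
f(\sigma),&\text{if }\sigma^{-1}(1)\in\mu^\circ,\\
0,&\text{otherwise.}
\end{cases}
\]
Let $\one\in M$ be the indicator function of the fillings without descents. Let
$\cL$ be the smallest $\Q[\alpha,\hbar]$-submodule of $M$ that contains $\one$ and
is stable under all $X_i$, all $T_i$, and $\Pi$. It is bigraded, with these
operators of bidegrees $(1,0)$, $(0,0)$ and $(0,1)$. An element of bidegree
$(a,b)$ is supported on fillings of major index $b$, and its values are
homogeneous of degree $a$.

Order the fillings totally: $\sigma<\tau$ if $\Des(\sigma)<\Des(\tau)$, or if the
descent sets are equal and $\sigma$ has the larger entry in the last cell where
$\sigma$ and $\tau$ differ. The \emph{leading filling} of $0\ne f\in M$ is the
smallest $\sigma$ with $f(\sigma)\ne0$.

\begin{thm}[See Subsection 5.1]\label{model}
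The operators $T_i$ define an action of $S_n$ on $\cL$, and
\[
\cL/(\alpha,\hbar)\cL\cong R_\mu
\]
as bigraded $S_n$-modules. The module $\cL$ is free over $\Q[\alpha,\hbar]$, with
a basis $\{f_\sigma\}$ in which $f_\sigma$ has leading filling $\sigma$ and
bidegree $(\inv(\sigma),\maj(\sigma))$. The value $f_\sigma(\sigma)$ is the
explicit product $\Lambda_\sigma$ of \eqref{Lambda}. The elements $f_\sigma$ with
$\Des(\sigma)=D$ give a basis of $R_{\mu,D}$.
\end{thm}

\subsubsection{Decomposition into Irreducibles}

The part of $R_\mu$ of $x$-degree zero is the Garsia--Procesi ring
\cite{GP}, \cite[\S3.1]{GH96}, the cohomology ring of a Springer fibre. Its
graded decomposition is given by the cocharge rule of Lascoux and
Sch\"utzenberger \cite{LS}. In Subsection~6.2 we attach to each semistandard
tableau $T$ of content $\mu$ a set $\Des_\mu(T)\subseteq\mu^\circ$, whose major
index is the cocharge of $T$.

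\begin{thm}[See Subsection 6.2]\label{gp}
The multiplicity of the irreducible $S_n$-module of shape $\la$ in the part of
$R_{\mu,D}$ of $x$-degree zero is the number of semistandard tableaux $T$ of shape
$\la$ and content $\mu$ with $\Des_\mu(T)=D$.
\end{thm}

For one column this is \cite[Theorem 4.1]{ABR}. Theorem~\ref{ungraded} gives the
multiplicities in all of $R_{\mu,D}$, ignoring the $x$-degree. We do not obtain a
tableau rule for each positive $x$-degree; that would give a combinatorial formula
for all $q,t$-Kostka polynomials.

\section{Preliminaries}

\subsection{Notations}

We write $\chi(\cdot)$ for the truth value, $0$ or $1$, of a statement, and
$[a,b]$ for an interval of integers. If $c$ is the $p$-th cell in reading order,
put $\phi(c):=(n+1)^p$. The value of a numerical function on a set of cells means
the sum of its values. Put
\[
\kappa(\sigma):=-\sum_{c\in\mu}\phi(c)\sigma(c).
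\]
Then $D<D'$ if and only if $\phi(D)<\phi(D')$. The order on fillings is the
lexicographic order on the pairs $(\phi(\Des(\sigma)),\kappa(\sigma))$.

If the entry $1$ of $\sigma$ lies in the cell $c$, then $c$ is not a descent of
$\sigma$, whereas $c^+$ is a descent if it belongs to $\mu$. Moreover,
\begin{equation}\label{rot}
\Des(\sigma^\dagger)=\bigl(\Des(\sigma)\setminus\{c^+\}\bigr)\cup
\bigl(\{c\}\cap\mu^\circ\bigr).
\end{equation}
So, if $c\in\mu^\circ$, passing from $\sigma$ to $\sigma^\dagger$ raises
$d_\sigma(c)$ by one and leaves the other values of $d_\sigma$ unchanged. In this
case $\maj(\sigma^\dagger)=\maj(\sigma)+1$ and
$\Des(\sigma^\dagger)>\Des(\sigma)$.

\subsection{The Descent Basis}

By \cite{GS}, or \cite[Corollary 3.6]{ABR}, the coinvariant algebra of $S_h$ has
the basis
\[
\prod_{i\,:\,\pi(i)>\pi(i+1)}y_{\pi(1)}\cdots y_{\pi(i)}\qquad(\pi\in S_h).
\]
Applying this to each column, read from top to bottom, shows that the monomials
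$a_\sigma$ form a basis of $V$. In particular $\dim V=n!$. The group $S_n$ acts on
$V$ by permuting the variables and the summands $V_C$, and $\psi$ is equivariant.

\subsection{Symmetric Functions}

For $I\subseteq[n-1]$, let $F_I$ be the sum of the monomials
$z_{i_1}\cdots z_{i_n}$ with $i_1\le\dots\le i_n$ and $i_p<i_{p+1}$ for all
$p\in I$. Let $\Gamma_I\subseteq S_n$ be the subgroup generated by the
transpositions $s_i=(i,i+1)$ with $i\notin I$. The monomial coefficients of a
Frobenius characteristic are the dimensions of the invariants of Young subgroups.
Hence, for a finite dimensional bigraded $S_n$-module $U$,
\begin{equation}\label{frob}
\Frob(U)=\sum_K b_KF_K
\quad\Longleftrightarrow\quad
\Hilb(U^{\Gamma_I})=\sum_{K\subseteq I}b_K\ \text{ for all }I.
\end{equation}
We shall use the following two results.

\begin{haiman}[\cite{Hai}]
$\Frob(R_\mu)=\widetilde H_\mu(z;q,t)$. In particular, $\dim R_\mu=n!$.
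\end{haiman}

\begin{hhl}[{\cite[Theorem 2.2 and \S\S3--4]{HHL}}]
\[
\widetilde H_\mu(z;q,t)=\sum_\sigma q^{\inv(\sigma)}t^{\maj(\sigma)}F_{\iDes(\sigma)} .
\]
For each $D\subseteq\mu^\circ$, the sum
$G_{\mu,D}:=\sum_{\Des(\sigma)=D}q^{|\Inv(\sigma)|}F_{\iDes(\sigma)}$
is the LLT polynomial of a tuple of ribbons, one for each column, whose descents
are prescribed by $D$.
\end{hhl}

\section{Construction of the Seminormal Model}

In this section we show that setting $\hbar=0$ maps $\cL$ onto the image of
$\psi$ (Subsection~3.2). We then bound that image from below (Subsection~3.3).

\subsection{The Action of the Symmetric Group}

Let $\widetilde T_i$ be the operator on $M$ given by the third line of \eqref{T}
for all $\sigma$. If $i$ is directly above $i+1$ then $\delta=\hbar$, and if $i+1$
is directly above $i$ then $\delta=-\hbar$. Hence
\begin{equation}\label{TN}
\widetilde T_i=T_i+N_i,\qquad
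(N_if)(\sigma)=2\,\chi(i+1\text{ is directly above }i)\,f(s_i\sigma).
\end{equation}
Let $M_D$ be the space of functions supported on fillings with descent set $D$.
Then $T_i$ preserves each $M_D$, and $N_i$ maps $M_D$ into
$\bigoplus_{c\notin D}M_{D\cup\{c\}}$.

\begin{cla}\label{rel}
The operators $T_i$ satisfy the Coxeter relations of $S_n$ and fix $\one$. Also
\[
\Pi T_{i+1}=T_i\Pi\quad(1\le i\le n-2),\qquad \Pi^2T_1=T_{n-1}\Pi^2 .
\]
\end{cla}

\begin{proof}
The $\xi_c$ are distinct, so every element of $M$ is a polynomial in
$X_1,\dots,X_n$ over $\Q(\alpha,\hbar)$. On such polynomials $\widetilde T_i$ acts
as $s_i+\hbar\partial_i$, where $\partial_i$ is the divided difference. These
operators satisfy the Coxeter relations, since they define the polynomial
representation of the degenerate affine Hecke algebra \cite{Lu}. Grade $M$ by
$|D|$. Taking the parts of degree zero in these relations gives the same relations
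for the $T_i$.

The equality $T_i\one=\one$ follows from \eqref{T}. The coefficients in \eqref{T}
depend only on the cells of $i$ and $i+1$, which gives $\Pi T_{i+1}=T_i\Pi$. It
also gives the last relation, because $\Pi^2$ discards exactly the fillings in
which $1$ or $2$ lies in the bottom row, and this condition is symmetric in $1$
and $2$.
\end{proof}

If $i$ and $i+1$ lie in the same column, in rows $r$ and $r'$, then
$\hbar/\delta=1/(r-r')$. Otherwise $\hbar/\delta$ vanishes at $\hbar=0$. We may
therefore set $\hbar=0$ in the operators and in the elements of $\cL$. We denote
the result by a bar. The operators $\bar T_i$ and $\Pi$ act on the space $N$ of
$\Q$-valued functions on fillings, and satisfy Claim~\ref{rel}.

\begin{cla}\label{invariant}
If $f$ is a nonzero $\Gamma_I$-invariant element of $M$ or of $N$, then its
leading filling $\sigma$ satisfies $\iDes(\sigma)\subseteq I$.
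\end{cla}

\begin{proof}
Suppose that $i\in\iDes(\sigma)\setminus I$. If $i+1$ is directly above $i$, then
invariance gives $f(\sigma)=-f(\sigma)$. Otherwise the third line of \eqref{T}
applies. There $1-\hbar/\delta\ne0$, also at $\hbar=0$, so invariance gives
$f(\sigma)=f(s_i\sigma)$; and $s_i\sigma<\sigma$. In both cases $f(\sigma)=0$, a
contradiction.
\end{proof}

\subsection{The Specialization $\hbar=0$}

Let $L\subseteq V[\alpha]$ be the image of $\psi$. Let $N_{\ge D}\subseteq N$
consist of the functions supported on fillings $\sigma$ with $\Des(\sigma)\ge D$.

\begin{lem}\label{special}
There is an $S_n$-equivariant isomorphism $\Phi:V\to N$, taking degree to major
index, such that $\Phi(V_{\ge D})=N_{\ge D}$ for all $D$. Its $\Q[\alpha]$-linear
extension maps $L$ onto $\bar\cL$. Each $V_{\ge D}$ is stable under $S_n$ and under
multiplication by the $y_i$.
\end{lem}

\begin{proof}
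Let $S_n$ act on $N$ through the $\bar T_i$. Let $e_C$ be multiplication by the
indicator of the fillings with $C(\sigma)=C$. Then $we_C=e_{wC}w$ for $w\in S_n$.

\emph{Step 1: the action of the $y_i$.}
Let $\gamma:=s_1s_2\cdots s_{n-1}$ and $Y_n:=\Pi\gamma$. Since
$C(\sigma^\dagger)=\gamma^{-1}C(\sigma)$, the operator $Y_n$ commutes with every
$e_C$. Since $\gamma s_i=s_{i+1}\gamma$ for $i\le n-2$, it commutes with
$s_1,\dots,s_{n-2}$. So $Y_{w(n)}:=wY_nw^{-1}$ is well defined. By
Claim~\ref{rel},
\[
Y_ns_{n-1}Y_n=\Pi^2u,\qquad u:=s_2\cdots s_{n-1}\gamma .
\]
As $u(n)=1$ and $u(n-1)=2$, we have $us_{n-1}=s_1u$. Thus $Y_ns_{n-1}Y_n$ commutes
with $s_{n-1}$, which means that $Y_nY_{n-1}=Y_{n-1}Y_n$. By conjugation all the
$Y_i$ commute. Each raises the major index by one.

\emph{Step 2: the map.}
For $p\in V_C$ put $\Phi(p):=p(Y)e_C\one$. To see that this is well defined, let
$p$ be homogeneous of positive degree and invariant under the stabilizer of $C$.
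The sum of the translates of $p(Y)e_C\one$ over the cosets of this stabilizer is
$S_n$-invariant, and is supported on fillings of positive major index. The only
filling with $\iDes(\sigma)=\emptyset$ has major index zero, so the sum vanishes by
Claim~\ref{invariant}. Its terms have disjoint supports, hence
$p(Y)e_C\one=0$. The map $\Phi$ is equivariant because $\one$ is invariant.

\emph{Step 3: bijectivity.}
The image $N'$ of $\Phi$ is the smallest subspace that contains all $e_C\one$ and
is stable under $S_n$ and $\Pi$. It is stable under the $e_C$. Let $Z_i$ be
multiplication by the row number of the entry $i$. Then
\[
\bar T_iZ_i-Z_{i+1}\bar T_i=Z_i\bar T_i-\bar T_iZ_{i+1}
=\chi(i\text{ and }i+1\text{ lie in the same column}),
\]
and the right side is a sum of operators $e_C$. The other $Z_j$ commute with
$\bar T_i$, and $Z_i\Pi=\Pi Z_{i+1}$ with indices modulo $n$. Each $e_C\one$ is the
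indicator of a single filling, so it is an eigenvector of all the $Z_i$. Therefore
$N'$ is stable under the $Z_i$. The $Z_i$ and the $e_C$ separate the fillings, so
$N'$ is spanned by indicators of single fillings.

We show by induction on $\maj(D)$ that $N'$ contains the indicators of all
fillings with descent set $D$. These fillings are the linear extensions of a poset
on $\mu$. They are therefore connected by exchanges of entries $i,i+1$ that are not
vertically adjacent. By \eqref{T}, it suffices to find one of them in $N'$. This is
clear for $D=\emptyset$. Otherwise, the highest cell of $D$ in some column is a
maximal element of the poset, so some filling with descent set $D$ has $n$ in that
cell. Its indicator is obtained by applying $\Pi$ to the indicator of a filling of
smaller major index. Thus $N'=N$, and $\Phi$ is bijective since $\dim V=n!$.

\emph{Step 4: the filtration.}
We have $\Pi^m=Y_n\cdots Y_{n-m+1}\gamma^{-m}$. So for $A\subseteq[n]$ with
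$|A|=m$,
\[
\prod_{i\in A}Y_i=w\,\Pi^m\gamma^mw^{-1},\qquad\text{where }w([n-m+1,n])=A .
\]
Apply this operator to the indicator of a filling $\tau$ with $C(\tau)=C$.
Permutations preserve descent sets. By \eqref{rot}, every filling $\tau'$ in the
support of the result has $d_{\tau'}-d_\tau$ equal to the indicator of a set of
cells, of which $|A\cap C_j|$ lie in column $j$.

Now $a_\sigma=\prod_{k\ge1}\prod_{i\in A_k}y_i$, where
$A_k:=\{\sigma(c)\mid d_\sigma(c)\ge k\}$, and $\sigma^{-1}(A_k)$ consists of the
topmost cells of each column. Let $\tau$ lie in the support of $\Phi(a_\sigma)$.
It follows that, for every $r$, the sum of $d_\tau$ over the lowest $r$ cells of a
column is at least the corresponding sum of $d_\sigma$. Hence, in each column where
$\Des(\tau)$ and $\Des(\sigma)$ differ, the lowest cell where they differ belongs
to $\Des(\tau)$. Thus $\Des(\tau)\ge\Des(\sigma)$. This proves
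$\Phi(V_{\ge D})\subseteq N_{\ge D}$, and the dimensions are equal.

Finally, $N_{\ge D}$ is stable under $S_n$ and $\Pi$, hence under the $Y_i$. On
$e_CN[\alpha]$ the operator $\bar X_i$ is the scalar $\alpha_j$ with $i\in C_j$.
Therefore $\bar\cL=\Q[\alpha][\bar X,Y]\,\one=\Phi(L)$.
\end{proof}

\subsection{A Lower Bound}

Choose a bigraded $S_n$-stable complement $H$ to $I_\mu$ in $\Q[x,y]$, so that
$H\cong R_\mu$.

\begin{lem}\label{lower}
\begin{itemize}
\item[(1)] If $\psi(p)=0$ then $p|_{\alpha=0}\in I_\mu$. Hence
$\psi(p)\mapsto p|_{\alpha=0}+I_\mu$ defines a surjection $L/(\alpha)L\to R_\mu$.
\item[(2)] The restriction of $\psi$ to $\Q[\alpha]\otimes H$ is injective.
\end{itemize}
\end{lem}

\begin{proof}
Introduce a variable $\beta_r$ for each row. For $p\in\Q[\alpha][x,y]$, let
$p(\sigma)$ be obtained by substituting $(x_i,y_i)=(\alpha_j,\beta_r)$ whenever
$\sigma(r,j)=i$. Let $\sgn(\sigma)$ be the sign of the reading word, and put
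\[
A:=\prod_{(r,j)\in\mu}\prod_{j'<j}(\alpha_j-\alpha_{j'}),\qquad
B:=\prod_{(r,j)\in\mu}\prod_{r'<r}(\beta_r-\beta_{r'}),
\]
\[
\theta(p):=\frac1{AB}\sum_\sigma\sgn(\sigma)\,p(\sigma).
\]
The Newton polynomial
$\nu_{(r,j)}:=\prod_{j'<j}(x-\alpha_{j'})\prod_{r'<r}(y-\beta_{r'})$ vanishes at
$(\alpha_{j'},\beta_{r'})$ unless $j'\ge j$ and $r'\ge r$. So the matrix of values
of the $\nu_c$, $c\in\mu$, at the $n$ points attached to $\mu$ is triangular, with
determinant $AB$. At these points Newton's interpolation formula gives
\[
x^ay^b=\sum_{(r,j)\in\mu}
\mathsf h_{a-j+1}(\alpha_1,\dots,\alpha_j)\,
\mathsf h_{b-r+1}(\beta_1,\dots,\beta_r)\,\nu_{(r,j)},
\]
where $\mathsf h_k$ is the complete symmetric polynomial. For a monomial
$p=\prod_ix_i^{a_i}y_i^{b_i}$ it follows that $\theta(p)$ is the determinant of the
matrix of these coefficients. It is a polynomial, and its constant term
$\theta_0(p)$ is the coefficient of $p$ in $\Delta_\mu$, the cells being taken in
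reading order. All monomials of $\Delta_\mu$ have the same multiset of exponents.
Therefore
\begin{equation}\label{ann}
I_\mu=\{p\in\Q[x,y]\mid\theta_0(pg)=0\text{ for all }g\in\Q[x,y]\}.
\end{equation}

Suppose that $\psi(p)=0$, and fix $C$. After the substitution $x_i=\alpha_j$,
$i\in C_j$, the polynomial $p$ is a sum of terms $eg$, where $e$ is a homogeneous
symmetric polynomial of positive degree in the variables of one block. The signed
sum of such a term over the fillings with $C(\sigma)=C$ is divisible by
$e(\beta)B$. Hence $\theta(p)|_{\beta=0}=0$. Since $\ker\psi$ is an ideal,
\eqref{ann} now gives (1).

For (2), let $\{p_i\}$ be a basis of $H$. By \eqref{ann} there are polynomials
$g_k$ with $\theta_0(p_ig_k)=\chi(i=k)$. So the matrix
$(\theta(p_ig_k)|_{\beta=0})$ is nonsingular. If $\sum_ib_i(\alpha)p_i\in\ker\psi$,
then the vector $(b_i)$ is annihilated by this matrix, and is therefore zero.
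\end{proof}

\section{Leading Coefficients}

In this section we bound $\cL$ from above. We define a rational function
$\Lambda_\sigma$ of degree $\inv(\sigma)$ (Subsection~4.1), and prove the following
lemma, one linear factor at a time (Subsections~4.2--4.4).

\begin{lem}[Divisibility Lemma]\label{div}
If $f\in\cL$ has leading filling $\sigma$, then
$f(\sigma)\in\Lambda_\sigma\cdot\Q[\alpha,\hbar]$.
\end{lem}

\subsection{Resonances}

A \emph{resonance} is a linear form $\eps=\xi_c-\xi_{c'}$, where $c$ and $c'$ are
cells of $\mu$ in different columns and $c$ precedes $c'$. Distinct resonances are
not proportional. By \eqref{T}, the values of the elements of $\cL$ have products of
resonances as denominators.

Fix a resonance $\eps=\alpha_j-\alpha_{j'}+m\hbar$; here $m\ge0$. Put
\[
c_r:=(r+m,j),\qquad c'_r:=(r,j'),\qquad k:=\min(h_j-m,\,h_{j'}).
\]
The pairs of cells that give $\eps$ are $(c_r,c'_r)$, $1\le r\le k$. At most one of
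$c_{k+1}$ and $c'_{k+1}$ belongs to $\mu$. We say that $\eps$ has \emph{type I} if
$c_{k+1}\notin\mu$, and \emph{type II} otherwise.

Extend a filling $\sigma$ by $\infty$ in row $0$ and by $0$ above each column. Write
\[
u_r:=\sigma(c_r),\qquad u'_r:=\sigma(c'_r),\qquad \iota_r:=\chi(u_r>u'_r).
\]
For $1\le r\le k$, call a number \emph{inside pair $r$} if it lies strictly between
$u_r$ and $u'_r$. Define
\[
t_r:=
\begin{cases}
\iota_r+\chi(u'_r>u'_{r-1})-\chi(u_r>u'_{r-1}),&\text{in type I,}\\
\iota_r+\chi(u_{r+1}>u_r)-\chi(u_{r+1}>u'_r),&\text{in type II.}
\end{cases}
\]
Equivalently, let $v_r:=u'_{r-1}$ in type I and $v_r:=u_{r+1}$ in type II. Then
\begin{equation}\label{t}
t_r=
\begin{cases}
1-\iota_r,&\text{if $v_r$ is inside pair $r$,}\\
\iota_r,&\text{otherwise.}
\end{cases}
\end{equation}
Put $g_\eps(\sigma):=d_\sigma(c_1)$ in type I and $g_\eps(\sigma):=0$ in type II.
Finally, define
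\begin{equation}\label{Lambda}
e_\eps(\sigma):=\sum_{r=1}^kt_r-g_\eps(\sigma),\qquad
\Lambda_\sigma:=\prod_\eps\eps^{\,e_\eps(\sigma)},
\end{equation}
where the product runs over all resonances.

\medskip\noindent\textbf{Example.} For $\mu=(2,1)$ the resonances are
$\eps_0=\alpha_1-\alpha_2$, of type II, and $\eps_1=\eps_0+\hbar$, of type I. The
fillings, listed by their reading words in increasing order, give
\[
\begin{array}{c|cccccc}
\sigma&123&132&231&213&312&321\\ \hline
\Lambda_\sigma&1&\eps_0&\eps_1&\eps_0/\eps_1&1&\eps_0\\
\inv(\sigma)&0&1&1&0&0&1
\end{array}
\]

\begin{cla}\label{degree}
$\deg\Lambda_\sigma=\inv(\sigma)$.
\end{cla}

\begin{proof}
Let $D:=\Des(\sigma)$. In both types
\[
e_\eps(\sigma)=\sum_{r=1}^k\chi(u_r>u'_r)-\sum_{r=1}^k\chi(u_{r+1}>u'_r)+b_\eps,
\]
where
\[
b_\eps=
\begin{cases}
|D\cap\{c'_2,\dots,c'_k\}|-d_\sigma(c_1),&\text{in type I,}\\
|D\cap\{c_2,\dots,c_{k+1}\}|,&\text{in type II.}
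\end{cases}
\]
Consider the pairs $(c,c')$ of cells in different columns with $c$ preceding $c'$.
Each occurs exactly once as $(c_r,c'_r)$. Such a pair is non-attacking exactly when
$c^-$ is a cell of $\mu$ preceding $c'$, that is, when it occurs as
$(c_{r+1},c'_r)$. Hence the first two sums, taken over all $\eps$, contribute
$|\Inv(\sigma)|$. It remains to show that $\sum_\eps b_\eps=-\arm(D)$.

Fix two columns $j<j'$, of heights $h\ge h'$. Their resonances are, up to sign,
$\alpha_j-\alpha_{j'}+m\hbar$ for $m\in[1-h',h-1]$. If $m\ge0$, then
$c_r=(r+m,j)$ and $c'_r=(r,j')$, and the type is I exactly when $m\ge h-h'$. If
$m<0$, then $c_r=(r-m,j')$, $c'_r=(r,j)$, $k=h'+m$, and the type is I.

A descent $(s,j')$ contributes $1$ for $m\in[h-h',h-s]$ and $-1$ for
$m\in[1-h',1-s]$. Its total contribution is zero.

For a descent $(s,j)$, put $U:=[s-h'-1,s-2]$ and $U':=[h-h',h-1]$. The descent
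contributes $-1$ for $m\in U'\setminus U$. It contributes $1$ for
$m\in U\setminus U'$, except for $m=s-h'-1$ when this number is negative. Since
$|U|=|U'|$, its total contribution is $-\chi(s\le h')$. Summing over $j'>j$ gives
$-\arm(s,j)$.
\end{proof}

\subsection{A Local Lattice}

For the rest of this section fix a resonance $\eps$. Let $\cO$ be the localization
of $\Q[\alpha,\hbar]$ at the prime ideal $(\eps)$, and let $P\subseteq M$ be the
$\cO$-algebra generated by $X_1,\dots,X_n$. It is stable under the operators
$\widetilde T_i$, and under the rotation $\rho$ defined by
$(\rho f)(\sigma^\dagger):=f(\sigma)$.

Define integer weights $W(c)$ as follows. Cells outside $\mu^\circ$ have weight
$0$. If one of $c_{k+1},c'_{k+1}$ belongs to $\mu$, it has weight $2$. Put
\[
\eta:=W(c'_{k+1})-W(c_{k+1}).
\]
Thus $\eta\in\{0,2\}$ in type I, and $\eta=-2$ in type II. Put
\[
W(c_r):=5n,\qquad W(c'_r):=5n+\eta\qquad(2\le r\le k).
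\]
All remaining cells of $\mu^\circ$ have weight $1$. Then $W$ is positive on
$\mu^\circ$, and
\begin{equation}\label{eta}
W(c'_r)-W(c_r)=\eta\qquad(2\le r\le k+1).
\end{equation}
The weight of a filling is $W(\sigma):=W(\Des(\sigma))$. This defines a grading of
$M$. Let $P^W\subseteq M$ be the associated graded module of $P$. Its component of
weight $w$ consists of the weight $w$ components of those elements of $P$ that
vanish on all fillings of smaller weight.

\begin{lem}\label{local}
Let $G$ be multiplication by the function $\sigma\mapsto\eps^{g_\eps(\sigma)}$.
Then $G\cL\subseteq P^W$.
\end{lem}

\begin{proof}
The function $G\one=\one$ is the weight zero component of the constant $1\in P$.
So it suffices to show that $P^W$ is stable under the conjugates by $G$ of $X_i$,
$T_i$ and $\Pi$. We use the following observation. If an operator preserves $P$,
and is the sum of a homogeneous operator $U$ and of terms of larger weight, then
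$U$ preserves $P^W$.

The operator $G$ is scalar on each $M_D$, so it commutes with $X_i$ and $T_i$. The
$X_i$ preserve $P^W$ because they are homogeneous. The $T_i$ preserve it by
\eqref{TN}, since $W$ is positive on $\mu^\circ$.

Partition $\mu$ into classes according to the value of $\xi_c$ modulo $\eps$. The
classes are the pairs $\{c_r,c'_r\}$, $1\le r\le k$, and singletons. For a class
$E$, let $e_E$ be the indicator of the fillings with $\sigma^{-1}(1)\in E$. The
polynomials $\prod_{c\in E}(z-\xi_c)$ and $\prod_{c\notin E}(z-\xi_c)$ generate the
unit ideal of $\cO[z]$. Hence $e_E$ is a polynomial in $X_1$ over $\cO$, and
$\rho e_E$ preserves $P$.

By \eqref{rot}, if the entry $1$ lies in $c$ then $\rho$ changes the weight by
$W(c)-W(c^+)$. Also $G\Pi G^{-1}e_E=\Pi e_E$, with one exception: in type I, for
$E=\{c_1,c'_1\}$, it equals $\eps\,\Pi e_E$. We consider the classes in turn.

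If $E$ is a singleton, then $\Pi e_E$ is either zero or the homogeneous operator
$\rho e_E$. If $E=\{c_r,c'_r\}$ with $r\ge2$, then $\Pi e_E=\rho e_E$, and this is
homogeneous by \eqref{eta}.

Let $E=\{c_1,c'_1\}$. The cell $c'_1$ lies in the bottom row. If $c_1$ does too,
then $\Pi e_E=0$. So assume that $c_1\in\mu^\circ$, in which case $W(c_1)=1$. In
type I, the operator
\[
\eps\,\Pi e_E=\rho\,e_E\,(X_1-\xi_{c'_1})
\]
is homogeneous and preserves $P$. In type II, \eqref{eta} gives
\[
\bigl(W(c'_1)-W(c'_2)\bigr)-\bigl(W(c_1)-W(c_2)\bigr)=-1-\eta=1 .
\]
Thus $\rho e_E$ is the sum of the homogeneous operator $\Pi e_E$ and of a term of
larger weight. In every case the observation applies.
\end{proof}

\subsection{Flips}

For $B\subseteq[k]$, let $\sigma^B$ be obtained from $\sigma$ by \emph{flipping}
the pairs $r\in B$, that is, by exchanging the entries of $c_r$ and $c'_r$.

\begin{cla}\label{difference}
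Let $B_1,\dots,B_e$ be disjoint subsets of $[k]$, and let $p\in P$. Then
\[
\sum_{K\subseteq[e]}(-1)^{|K|}\,p\bigl(\sigma^{\bigcup_{i\in K}B_i}\bigr)\in\eps^e\cO .
\]
\end{cla}

\begin{proof}
We may assume that $p$ is a monomial in $X_1,\dots,X_n$. The flips of the sets
$B_i$ affect disjoint sets of variables, and change their values by $\pm\eps$. So
the sum factors, with one factor divisible by $\eps$ for each $i$.
\end{proof}

Write $\tau\prec\sigma$ if $W(\tau)<W(\sigma)$, or if $W(\tau)=W(\sigma)$ and
$\tau<\sigma$. The following lemma is the combinatorial core of the proof.

\begin{lem}\label{flips}
For every filling $\sigma$ there are $\sum_{r=1}^kt_r$ disjoint nonempty subsets of
$[k]$ such that $\sigma^B\prec\sigma$ for every nonempty union $B$ of them.
\end{lem}

\begin{proof}
By \emph{level $r$} we mean the two possible descents at $c_r$ and $c'_r$. They
compare pair $r$ with pair $r-1$.

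\emph{Step 1: blocks and segments.}
For $2\le r\le k$, call level $r$ \emph{tied} if pairs $r-1$ and $r$ interlace,
that is, if each has exactly one of its entries inside the other. This property is
not affected by flips.

At a level that is not tied, the intervals spanned by the two pairs are disjoint or
nested. The number of descents at this level is then unaffected by flips, and their
positions depend on the flip of at most one of the two pairs.

At a tied level the number of descents takes two consecutive values. It changes
exactly when one of the two pairs is flipped and the other is not. Call a tied level
\emph{high} if $\sigma$ gives the larger value.

Cut $[k]$ between $r-1$ and $r$ whenever level $r$ is not tied, and call the
resulting intervals \emph{blocks}. Cut the blocks at the high levels, and call the
resulting intervals \emph{segments}. A block $B$ is \emph{late} if
$\sigma^B\prec\sigma$. Choose all the segments of each late block, and all but one
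of the segments of each other block.

Let $B$ be a nonempty union of chosen segments. If $B$ is not a union of blocks,
flipping $B$ lowers the number of descents at some high level, and raises it at none
of the levels $2,\dots,k$. The weight of a filling differs by at most $2n$ from $5n$
times its number of descents at these levels. Hence $W(\sigma^B)<W(\sigma)$.

If $B$ is a union of blocks, then all of them are late. By the description of untied
levels, the change in the triple $(W,\phi\circ\Des,\kappa)$ caused by flipping $B$
is the sum of the changes caused by its blocks. The order $\prec$ is the
lexicographic order on these triples, so again $\sigma^B\prec\sigma$.

It remains to count the chosen segments, that is, to prove that
\begin{equation}\label{count}
\#\{\text{high levels}\}+\#\{\text{late blocks}\}=\sum_{r=1}^kt_r .
\end{equation}

\emph{Step 2: the effect of flipping a block.}
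Put $\omega(c):=W(c)+\zeta\phi(c)$ on $\mu^\circ$, and $\omega(c):=0$ elsewhere.
Here $\zeta>0$ is so small that $\zeta\phi(\mu)<1/2$. Then $\omega$ orders the
descent sets as the pair $(W,\phi)$ does. Let
$\eta_r:=\omega(c'_r)-\omega(c_r)$ for $1\le r\le k+1$. The cells $c_r$ and
$c'_{r+1}$ both precede $c'_r$. So \eqref{eta} and the definition of $\phi$ give
\begin{equation}\label{mono}
\begin{array}{ll}
\eta_1\le0,\quad \eta_2>\eta_3>\dots>\eta_{k+1}\ge0,&\text{in type I;}\\[2pt]
0\ge\eta_1>\eta_2>\dots>\eta_{k+1},&\text{in type II.}
\end{array}
\end{equation}
Moreover, $\eta_1=0$ only if $c_1$ lies in the bottom row, and $\eta_{k+1}=0$ only
if neither $c_{k+1}$ nor $c'_{k+1}$ belongs to $\mu$.

Let $B=[a,b]$ be a block. Define $z_r:=\iota_r$ for $r\in B$, and
\begin{align*}
z_{a-1}&:=
\begin{cases}
1-\iota_a,&\text{if $u_{a-1}$ or $u'_{a-1}$ is inside pair $a$,}\\
\iota_a,&\text{otherwise;}
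\end{cases}\\
z_{b+1}&:=
\begin{cases}
1-\iota_b,&\text{if $u_{b+1}$ or $u'_{b+1}$ is inside pair $b$,}\\
\iota_b,&\text{otherwise.}
\end{cases}
\end{align*}
We claim that
\begin{equation}\label{alt}
\omega(\Des(\sigma))-\omega(\Des(\sigma^B))=\sum_{r=a}^{b+1}\eta_r\,(z_{r-1}-z_r).
\end{equation}
Only the levels $a,\dots,b+1$ are affected by the flip.

For $a<r\le b$, the flip exchanges the descents at $c_r$ and $c'_r$. Since the two
pairs interlace,
\[
\chi(u'_r>u'_{r-1})-\chi(u_r>u_{r-1})=\iota_{r-1}-\iota_r ,
\]
which gives the term of index $r$.

At level $a$, nothing changes unless $u_{a-1}$ or $u'_{a-1}$ is inside pair $a$. In
that case both are inside if $a\ge2$, and only $u_0$ is inside if $a=1$. Then $c_a$
is a descent exactly when $\iota_a=1$; and, for $a\ge2$, the cell $c'_a$ is a descent
exactly when $\iota_a=0$. The contribution is $\eta_a(1-2\iota_a)$, as required.

At level $b+1$, nothing changes unless $u_{b+1}$ or $u'_{b+1}$ is inside pair $b$. In
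that case each of $c_{b+1},c'_{b+1}$ that belongs to $\mu$ has its entry inside pair
$b$. The first is then a descent exactly when $\iota_b=0$, and the second exactly
when $\iota_b=1$. The contribution is $\eta_{b+1}(2\iota_b-1)$. This proves
\eqref{alt}.

\emph{Step 3: the late blocks.}
We show that $B$ is late if and only if $t_a=1$ in type I, and if and only if
$t_b=1$ in type II.

Suppose first that $z_{a-1}=\dots=z_{b+1}$. By \eqref{alt} the flip preserves the
descent set. It lowers $\kappa$ exactly when the common value is $1$. By \eqref{t},
this value is $t_a$ in type I and $t_b$ in type II.

Otherwise, the nonzero differences $z_{r-1}-z_r$ alternate in sign, and the
corresponding $\eta_r$ are nonzero. We apply \eqref{mono}. In type II the sum
\eqref{alt} has the sign of its last nonzero term. It is therefore positive exactly
when $z_{b+1}=1$; and $z_{b+1}=t_b$. In type I with $a\ge2$, the sum has the sign of
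its first nonzero term. It is positive exactly when $z_{a-1}=1$; and $z_{a-1}=t_a$.
In type I with $a=1$, the term $r=1$, if nonzero, has the sign of $2\iota_1-1$. So
does the sum of the remaining terms, if any of them is nonzero. Thus the sum is
positive exactly when $\iota_1=1$; and $\iota_1=t_1$. In all these cases the sum is
nonzero, so its sign decides whether $B$ is late.

\emph{Step 4: the high levels.}
Let level $r$ be tied. Flipping pair $r$ changes only the descent above the entry of
pair $r-1$ that is inside pair $r$. If that entry is $u'_{r-1}$, the level is high
exactly when $\iota_r=0$. If it is $u_{r-1}$, the level is high exactly when
$\iota_r=1$. By \eqref{t}, in type I the level is high if and only if $t_r=1$.

Similarly, consider flipping pair $r-1$. If $u_r$ is inside pair $r-1$, the level is
high exactly when $\iota_{r-1}=0$. If $u'_r$ is inside, it is high exactly when
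$\iota_{r-1}=1$. So in type II the level is high if and only if $t_{r-1}=1$.

Summing the conclusions of Steps 3 and 4 over all blocks gives \eqref{count}.
\end{proof}

\subsection{Proof of Lemma~\ref{div}}

Let $f\in\cL$ have leading filling $\sigma$, and let $\eps$ be a resonance. By
Lemma~\ref{local} there is $p\in P$ that vanishes on the fillings of weight less
than $W(\sigma)$ and agrees with $Gf$ on those of weight $W(\sigma)$. Thus
$p(\tau)=0$ for all $\tau\prec\sigma$. Apply Claim~\ref{difference} to the sets of
Lemma~\ref{flips}. Only the term $p(\sigma)$ survives, so
\[
\eps^{g_\eps(\sigma)}f(\sigma)=p(\sigma)\in\eps^{t_1+\dots+t_k}\cO .
\]
Hence $f(\sigma)/\Lambda_\sigma$ has no pole along any resonance. Its denominator is
a product of resonances, so it is a polynomial. \qed

\section{Characters of Descent Representations}

We now compare the bounds of Sections 3 and 4.

\subsection{Proof of Theorem~\ref{model}}

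Let $I\subseteq[n-1]$, and put
\[
\mathcal H_I:=\sum_{\iDes(\sigma)\subseteq I}q^{\inv(\sigma)}t^{\maj(\sigma)} .
\]
By Haiman's Theorem, the Haglund--Haiman--Loehr Formula and \eqref{frob}, this is
the Hilbert series of $H^{\Gamma_I}$. All inequalities below are coefficientwise.

Filter $\cL^{\Gamma_I}$ by leading fillings. By Claim~\ref{invariant}, the factor at
$\sigma$ is zero unless $\iDes(\sigma)\subseteq I$. By Lemma~\ref{div}, evaluation
at $\sigma$ embeds this factor in $\Lambda_\sigma\Q[\alpha,\hbar]$. So
Claim~\ref{degree} gives
\begin{equation}\label{upper}
\Hilb(\cL^{\Gamma_I})\le\frac{\mathcal H_I}{(1-q)^{\ell+1}} .
\end{equation}
On the other hand, multiplication by $\hbar$ is injective on $\cL$, and
$\cL/\hbar\cL$ maps onto $L$ by Lemma~\ref{special}. Taking invariants is exact over
$\Q$. Using Lemma~\ref{lower}(2), we get
\begin{equation}\label{lowerb}
\Hilb(\cL^{\Gamma_I})=\frac{\Hilb\bigl((\cL/\hbar\cL)^{\Gamma_I}\bigr)}{1-q}
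\ge\frac{\Hilb(L^{\Gamma_I})}{1-q}
\ge\frac{\mathcal H_I}{(1-q)^{\ell+1}} .
\end{equation}
Thus equality holds throughout.

Equality in \eqref{upper} means that, for every $\sigma$ with
$\iDes(\sigma)\subseteq I$, there is an element $f^I_\sigma\in\cL^{\Gamma_I}$ of
bidegree $(\inv(\sigma),\maj(\sigma))$, with leading filling $\sigma$ and with
$f^I_\sigma(\sigma)=\Lambda_\sigma$. By triangularity and Lemma~\ref{div}, these
elements form a basis of $\cL^{\Gamma_I}$ over $\Q[\alpha,\hbar]$.

Take $I=[n-1]$, so that $\Gamma_I$ is trivial, and write $f_\sigma:=f^I_\sigma$.
Equality in \eqref{lowerb} gives
\[
\cL/\hbar\cL\cong L=\psi(\Q[\alpha]\otimes H).
\]
Hence $L/(\alpha)L$ has the same dimension as $R_\mu$, and the surjection of
Lemma~\ref{lower}(1) is an isomorphism. This proves that
$\cL/(\alpha,\hbar)\cL\cong R_\mu$.

The elements $\bar f_\sigma$ form a basis of $\bar\cL$ over $\Q[\alpha]$. They are
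still triangular, because $\Lambda_\sigma$ is nonzero at $\hbar=0$. So those with
$\Des(\sigma)\ge D$ span $\bar\cL\cap N_{\ge D}[\alpha]$. By Lemma~\ref{special}
this module corresponds to $L\cap V_{\ge D}[\alpha]$, whose image in $R_\mu$ is
$J_{\ge D}$. Therefore the images of the $f_\sigma$ with $\Des(\sigma)\ge D$ form a
basis of $J_{\ge D}$, and those with $\Des(\sigma)=D$ give a basis of $R_{\mu,D}$.
\qed

\subsection{Proof of Theorem~\ref{main}}

By Lemma~\ref{special}, the space $V_{\ge D}[\alpha]$ is stable under $S_n$ and the
$y_i$. It is stable under the $x_i$, which multiply each $a_\sigma$ by some
$\alpha_j$. Hence $J_{\ge D}$ is a bihomogeneous $S_n$-stable ideal. Clearly
$J_{\ge\emptyset}=R_\mu$, and $J_{>\mu^\circ}=0$ by Lemma~\ref{lower}(1).

Let $\cL_{\ge D}$ consist of the elements of $\cL$ supported on fillings with
$\Des(\sigma)\ge D$. It is $S_n$-stable, and it is spanned by part of the basis
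$\{f_\sigma\}$. By Subsection~5.1,
\[
J_{\ge D}\cong\cL_{\ge D}/(\alpha,\hbar)\cL_{\ge D}.
\]
The module of $\Gamma_I$-invariants of $\cL_{\ge D}$ is free on the elements
$f^I_\sigma$ with $\Des(\sigma)\ge D$. Since taking invariants is exact, it follows
that
\[
\Hilb\bigl(R_{\mu,D}^{\Gamma_I}\bigr)
=\sum_{\Des(\sigma)=D,\ \iDes(\sigma)\subseteq I}q^{\inv(\sigma)}t^{\maj(\sigma)} .
\]
By \eqref{frob} this is the first formula of the theorem. The second follows from
the definition of $G_{\mu,D}$. \qed

\medskip\noindent\textbf{Remark.} Theorem~\ref{main} shows that every $G_{\mu,D}$
is Schur positive. This recovers the case of the Grojnowski--Haiman theorem
\cite{GrH} that occurs in Macdonald polynomials, without Kazhdan--Lusztig theory.

\section{Decomposition of Descent Representations}

We use standard properties of the Robinson--Schensted--Knuth correspondence
\cite[Chapter 7]{St}. The words with a given insertion tableau form one Knuth class.
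The strict descents of a word are the descents of its recording tableau. Finally,
\begin{equation}\label{schur}
s_\la=\sum_QF_{\Des(Q)}=\sum_QF_{n-\Des(Q)},
\end{equation}
where $Q$ runs through the standard tableaux of shape $\la$, and
$n-K:=\{n-i\mid i\in K\}$.

\subsection{Ungraded Multiplicities}

Number the cells of $\mu$ column by column, each column from top to bottom, and let
$p(c)$ be the number of the cell $c$.

\begin{thm}\label{ungraded}
The multiplicity in $R_{\mu,D}$ of the irreducible $S_n$-module of shape $\la$ is
the number of standard tableaux $Q$ of shape $\la$ with
$\Des(Q)\cap p(\mu^\circ)=p(D)$.
\end{thm}

\begin{proof}
Set $q=t=1$ in Theorem~\ref{main}. Standardizing equal entries in reading order
shows that the result is the generating function of all maps
$\mu\to\{1,2,\dots\}$ with descent set $D$. Read in the order $p$, these maps are
the words whose descent set meets $p(\mu^\circ)$ in $p(D)$. The words with a given
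recording tableau of shape $\la$ have generating function $s_\la$.
\end{proof}

\subsection{The Garsia--Procesi Ring}

Let $v$ be a word with $\mu_r$ letters $r$, for each $r$. It splits into $\ell$
\emph{standard subwords} \cite{LS}, as follows. For $r=1,2,\dots$, the subwords
$j=1,\dots,\mu_r$ in turn each claim a letter $r$. Subword $j$ scans $v$ leftwards,
cyclically, from its letter $r-1$ (from the right end if $r=1$), and claims the first
unclaimed $r$. Define
\[
\Des_\mu(v):=\{(r,j)\in\mu^\circ\mid
r\text{ is to the left of }r-1\text{ in subword }j\}.
\]
Then $\maj(\Des_\mu(v))$ is the cocharge of $v$. The next claim is the usual argument
for the Knuth invariance of cocharge, applied to each subword separately.

\begin{cla}\label{knuth}
The set $\Des_\mu(v)$ depends only on the Knuth class of $v$.
\end{cla}

\begin{proof}
A Knuth move exchanges two adjacent letters $a<b$. This has no effect if $b>a+1$. If
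$b=a+1$, the move is $aba\leftrightarrow baa$ or $bab\leftrightarrow bba$. Call these
three positions the window.

A scan that starts outside the window enters it from the right, and stops there
exactly when the window contains an unclaimed copy of the required letter. Now consider
a subword whose letter $a$ lies in the window. We claim that, if an unclaimed $b$
remains in the window at its turn, then it takes a $b$ in the window to the left of its
$a$. For $aba$ and $baa$, the right-hand $a$ belongs to the earlier subword, and no $b$
remains after that subword's turn. For $bba$ the assertion is clear. For $bab$, earlier
subwords take the right-hand $b$ first.

By induction, each letter of each subword has the same position in both words, or lies
in the window in both words. The relative order of consecutive letters of a subword is
also the same in both.
\end{proof}

For a semistandard tableau $T$ of content $\mu$, let $\Des_\mu(T):=\Des_\mu(v)$, where
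$v$ is any word with insertion tableau $T$.

\begin{proof}[Proof of Theorem~\ref{gp}]
We use the bijection of \cite[\S7]{HHL}. With the value $\infty$ in row $0$,
\[
\inv(\sigma)=\sum_{(c,c')}\Bigl(\chi(\sigma(c)>\sigma(c'))
+\chi(\sigma(c')>\sigma(c^-))-\chi(\sigma(c)>\sigma(c^-))\Bigr),
\]
where $c$ lies to the left of $c'$ in the same row. Each summand is $0$ or $1$. It is
$0$ exactly when $\sigma(c)$ is met before $\sigma(c')$ on counting upwards,
cyclically, from $\sigma(c^-)$.

Let $v(\sigma)$ be the word that lists the rows of the entries $n,n-1,\dots,1$. Then
$\inv(\sigma)=0$ if and only if the columns of $\sigma$ correspond to the standard
subwords of $v(\sigma)$. So $\sigma\mapsto v(\sigma)$ is a bijection from the fillings
with $\inv(\sigma)=0$ to the words of content $\mu$, and
$\Des(\sigma)=\Des_\mu(v(\sigma))$.

In such a filling $i+1$ never lies to the left of $i$ in the same row. Hence
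$i\in\iDes(\sigma)$ if and only if $n-i$ is a strict descent of $v(\sigma)$. By
Theorem~\ref{main}, the part of $R_{\mu,D}$ of $x$-degree zero has Frobenius
characteristic
\[
t^{\maj(D)}\sum_{\Des_\mu(v)=D}F_{n-\Des(v)} .
\]
By Claim~\ref{knuth} the sum runs over a union of Knuth classes. By \eqref{schur}, the
class of a tableau of shape $\la$ contributes $s_\la$.
\end{proof}

\end{document}
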